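\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\ns}{\nabla_{*}}
\newcommand{\calE}{\mathcal E}

\begin{document}

\title[Global Stability for Ideal MHD]{Global Sobolev Stability of Couette Flow for the 2D Ideal MHD Equations in the Shearing Box}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D magnetohydrodynamics (MHD) equations with no viscosity and no resistivity in the doubly periodic shearing box, near Couette flow and a uniform magnetic field with initial value $(\alpha,\beta)$. For almost every such field, all small mean-free Sobolev perturbations yield global solutions. They scatter to two Alfv\'en waves, while the vorticity and current grow linearly in time. For $\alpha>0$ and $\beta\downarrow0$ the permitted size of the perturbation is proportional to $\beta$. Up to a thin set of values of $\beta$, we thus obtain a cone of global solutions whose vertex is Couette flow with a constant horizontal field.
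\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The ideal MHD equations
\begin{align}\label{MHD}
\begin{split}
\p_tV+V\cdot\nabla V+\nabla\Pi&=B\cdot\nabla B,\\
\p_tB+V\cdot\nabla B&=B\cdot\nabla V,\\
\nabla\cdot V=\nabla\cdot B&=0
\end{split}
\end{align}
describe a conducting fluid with velocity $V$, magnetic field $B$ and total pressure $\Pi$ when both the viscosity $\nu$ and the resistivity $\kappa$ vanish. We are interested in their long time behavior near Couette flow and a uniform magnetic field,
\begin{align}\label{Couette}
V_s=(y,0),\qquad B_s=(\alpha+\beta t,\beta).
\end{align}
This is an exact solution. It is stationary if $\beta=0$. Otherwise the shear winds the vertical flux into a growing horizontal field.

Our setting is the shearing box, the standard local model of a sheared plasma \cite{HGB}. This means that
\begin{align*}
v(t,x,y)=(V-V_s)(t,x+ty,y),\qquad b(t,x,y)=(B-B_s)(t,x+ty,y)
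\end{align*}
and $\pi=\Pi(t,x+ty,y)$ are functions on $\T^2=(\R/2\pi\Z)^2$. With
\begin{align*}
\nabla_t=(\p_x,\p_y-t\p_x),\qquad \nabla_t^\perp=(t\p_x-\p_y,\p_x),\qquad L=\alpha\p_x+\beta\p_y,
\end{align*}
the perturbation solves
\begin{align}\label{pert}
\begin{split}
\p_tv+v_2e_1+\nabla_t\pi&=Lb+b\cdot\nabla_tb-v\cdot\nabla_tv,\\
\p_tb-b_2e_1&=Lv+b\cdot\nabla_tv-v\cdot\nabla_tb,\\
\nabla_t\cdot v=\nabla_t\cdot b&=0.
\end{split}
\end{align}
We take $v$ and $b$ mean-free, a property that is preserved in time. At $t=0$ this is only a normalization: the mean of $v$ is removed by a Galilean transformation, and the mean of $B$ defines $(\alpha,\beta)$.

Earlier work on \eqref{Couette} concerns $\beta=0$, mostly on $\T\times\R$.
\begin{itemize}
\item With dissipation, global stability is known for data that are small in terms of $\nu$ and $\kappa$. After the 3D result of Liss \cite{Liss}, Sobolev thresholds in 2D were obtained by Dolce \cite{Dolce} for full dissipation and by Knobel and Zillinger \cite{KZ} for horizontal resistivity. Wu, Yu and Zhu \cite{WYZ} recently reached the size $\min(\nu,\kappa)^{1/3}$ for sufficiently strong fields. For $\nu=0<\kappa$, Zhao and Zi \cite{ZZ} proved stability in Gevrey classes.
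\item For $\kappa=0<\nu$ there is norm inflation \cite{KZ,DKZ}.
\item The (in)stability of the ideal equations is raised as an open problem in \cite{KZ}. The linearized problem is well understood \cite{LWZ,Li}: $(v,b)$ stays bounded, while the vorticity and current grow like $t$. The closest nonlinear result is due to Knobel \cite{Knobel}. He proves stability of Gevrey perturbations of size $\eps$ up to times of order $\eps^{-1}$, and suggests that the growth of vorticity and current then leads to a breakdown.
\end{itemize}
Without shear, the ideal equations have global solutions near a constant field for localized data in the whole space \cite{BSS,CL,HXY}. That theory relies on the two families of Alfv\'en waves moving apart, which cannot happen in a periodic box.

In this article we show that the shear can take the place of both dissipation and dispersion. To our knowledge, this is the first nonlinear stability result for the ideal MHD equations near Couette flow that holds for all times. As in \cite{Liss,CZZ}, we impose a Diophantine condition on the field.

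\begin{defi}[Admissible fields]
Let $A\ge1$. We call $(\alpha,\beta)$ \emph{$A$-admissible} if $A^{-1}\le\alpha\le A$, $0<\beta\le A$ and
\begin{align}\label{dioph}
|\alpha k+\beta\xi|\ge A^{-1}(k^2+\xi^2)^{-1}\qquad\text{for all }(k,\xi)\in\Z^2\text{ with }k\ne0.
\end{align}
\end{defi}

For fixed $A$, the flux $\beta$ may be arbitrarily small. It plays the role that the dissipation has in a stability threshold.

\begin{theorem}\label{thm:main}
For every $A\ge1$ there is an integer $r=r(A)$ such that for every integer $s\ge5$ there are $c_0,C>0$, depending only on $A$ and $s$, with the following property. Let $(\alpha,\beta)$ be $A$-admissible and let $(v,b)_{in}$ be divergence-free and mean-free with
\begin{align*}
\|(v,b)_{in}\|_{H^{s+r}}=\eps\le c_0\beta.
\end{align*}
Then \eqref{pert} has a unique global solution in $C([0,\infty);H^{s+r})$, and for all $t\ge0$ the following hold.
\begin{enumerate}
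\item[(i)] \textbf{Stability and damping:}
\begin{align*}
\|(v,b)\|_{H^s}+(1+t)\|(v_2,b_2)\|_{H^{s-1}}\le C\eps.
\end{align*}
\item[(ii)] \textbf{Scattering:} Let $\phi$ be the mean-free function with $b=\beta\nabla_t^\perp\phi$. There are profiles $F^\pm$ with $\|F^\pm\|_{H^s}\le C\eps$ and
\begin{align*}
\big|(v_1\pm b_1)(t,x,y)-F^\pm\big(x+\phi(t,x,y)\pm\alpha t,\ y\pm\beta t\big)\big|\le\frac{C\eps}{1+t}.
\end{align*}
\item[(iii)] \textbf{Vorticity and current:}
\begin{align*}
\Big|\,\|\nabla_t^\perp\cdot(v\pm b)\|_{L^2}-t\|\p_xF^\pm\|_{L^2}\Big|\le C\eps.
\end{align*}
\end{enumerate}
Moreover, if $(v,b)_{in}$ is a sufficiently small nonzero multiple of fixed data that are not independent of $x$, then $\p_xF^+$ and $\p_xF^-$ do not both vanish.
\end{theorem}

As a first consequence, neither the strength of the field nor the signs of its components matter for stability.

\begin{cor}\label{cor:ae}
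For almost every $(\alpha,\beta)\in\R^2$ there is $r$ such that, for every integer $s\ge5$, all divergence-free and mean-free data of sufficiently small size $\eps$ in $H^{s+r}$ yield global solutions of \eqref{pert} that satisfy (i), with $C=C(\alpha,\beta,s)$.
\end{cor}

In the box, a small vertical flux is itself a small smooth perturbation of the stationary solution $V=(y,0)$, $B=(\alpha,0)$. Since Theorem \ref{thm:main} is uniform in $\beta$, it applies in every neighborhood of that solution.

\begin{cor}\label{cor:cone}
Let $\alpha>0$ and let $s\ge5$ be an integer. There are $N,c_0,C$ and a set $\mathcal B\subset(0,1)$, with $|(0,\beta_0)\setminus\mathcal B|\le C\beta_0^2$ for all $\beta_0\le1$, such that the following holds. Let $\beta\in\mathcal B$, let $(v,b)_{in}$ be divergence-free and mean-free, and let
\begin{align*}
V_{in}=(y,0)+v_{in},\qquad B_{in}=(\alpha,\beta)+b_{in},\qquad\|(v,b)_{in}\|_{H^N}\le c_0\beta.
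\end{align*}
Then the solution of \eqref{MHD} in the shearing box is global, and its velocity stays close to Couette flow: $\sup_{t\ge0}\|v\|_{H^s}\le C\|(v,b)_{in}\|_{H^N}$.
\end{cor}

Some remarks are in order.
\begin{itemize}
\item Finitely many derivatives suffice. For the Euler equations near Couette flow on $\T\times\R$, echo chains make Gevrey regularity necessary \cite{BM,DM}. Here a mode $(k,\xi)$ oscillates at its critical time $t=\xi/k$ with the frequency $k(\alpha+\beta t)$. The proof shows that this oscillation prevents such chains.
\item By (iii), the vorticity and current grow linearly for all time, and yet no breakdown occurs. In particular, the solutions in Corollary \ref{cor:cone} persist far beyond the time scale of \cite{Knobel}.
\item Some arithmetic condition is needed. If $\alpha/\beta$ is rational, then $b$ is unbounded already for the linearized equations (Proposition \ref{prop:lin}).
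\item Our results do not cover the case $\beta=0$ of \cite{KZ,Knobel}, nor the domain $\T\times\R$. The size $c_0\beta$ is obtained only when $\alpha$ and $\beta$ have the same sign, and we do not claim that it is optimal.
\end{itemize}

The proof works with the Els\"asser unknowns $(v\pm b)/\beta$ in coordinates in which the field lines are straight. In these coordinates only the vertical components, which decay like $t^{-1}$, enter the transport terms. At the highest order two terms remain that do not decay. One is removed by a change of unknowns and the other by a pair of weights.

Several of the tools have earlier sources. Coordinates adapted to the field lines are used in non-resistive MHD \cite{LXZ}. Our change of unknowns is a nonlinear version of Knobel's adapted velocity $v+\alpha^{-1}\p_x^{-1}b_2e_1$ \cite{Knobel}, in the spirit of Alinhac's good unknown \cite{Alinhac}. The multiplier $m$ in Subsection \ref{sec:energy} is a variant of those in \cite{BVW,Knobel}. Alfv\'en oscillations are also exploited in \cite{Liss,KZ,WYZ}.

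The article is organized as follows.
\begin{itemize}
\item Section \ref{sec:lin} treats a single mode of the linearized equations.
\item Section \ref{sec:boot} introduces the coordinates and reduces parts (i) and (ii) of Theorem \ref{thm:main} to a high frequency and a low frequency estimate. Its subsections prove these estimates.
\item Section \ref{sec:growth} establishes the growth of the vorticity and current and derives the two corollaries.
\end{itemize}

\subsection{Notations and conventions}
We set $\jt=1+t$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\T^2)$, $\|\cdot\|_n$ for the $H^n$ norm and $\|\cdot\|_\infty$ for the supremum norm. Constants in $\lesssim$ and $\approx$ depend only on $A$. Those in $\lesssim_N$ may also depend on the number of derivatives $N$. For a pair $f^\pm$ we write
\begin{align*}
f^u=\tfrac12(f^++f^-),\qquad f^h=\tfrac12(f^+-f^-),
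\end{align*}
and a norm of $f$ without superscript refers to the pair.

Frequencies are denoted by $K=(k,\xi)\in\Z^2$, and
\begin{align*}
K_t=(k,\xi-kt),\qquad\ell=\alpha k+\beta\xi.
\end{align*}
We identify Fourier multipliers with their symbols, and $\Delta_t=\nabla_t\cdot\nabla_t$. For $K\neq0$ we have
\begin{align}\label{freq}
|K_t|\ge\max(1,|k|),\qquad\jt|k|\le|K|+2|K_t|,\qquad\jt k^2\le3|K||K_t|.
\end{align}

We use the following standard facts.
\begin{itemize}
\item The Moser estimates \cite{Taylor} for smooth functions of $H^n\cap L^\infty$ functions, and for $|\gamma|+|\gamma'|\le n\le N$,
\begin{align}\label{moser}
\begin{split}
\|\p^\gamma f\,\p^{\gamma'}g\|&\lesssim_N\|f\|_\infty\|g\|_n+\|f\|_n\|g\|_\infty,\\
\|[\p^n,f]g\|&\lesssim_N\|\nabla f\|_\infty\|g\|_{n-1}+\|f\|_n\|g\|_\infty.
\end{split}
\end{align}
\item If $n\ge3$ and $\|\nabla f\|_{n-1}$ is small, then $\mathrm{id}+f$ is a diffeomorphism of $\T^2$, and composition with it or with its inverse is bounded on $H^n$, uniformly in $f$ \cite{IKT}.
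\item The system \eqref{pert} is locally well-posed in $H^N$, $N\ge3$, by the classical energy method (cf.\ \cite{Schmidt}). That method gives
\begin{align*}
\tfrac d{dt}\|(v,b)\|_N\lesssim_N\big(1+\jt\|(v,b)\|_{W^{1,\infty}}\big)\|(v,b)\|_N.
\end{align*}
A solution therefore continues, and keeps its regularity, while its $W^{1,\infty}$ norm is bounded.
\end{itemize}

\section{Linear stability}\label{sec:lin}

Fix $K$ with $k\ne0$. In the linearization of \eqref{pert} we write the Fourier coefficient of $v\pm b$ as $a^\pm(kt-\xi,k)/|K_t|$. Projecting the equations onto this unit vector gives
\begin{align}\label{ode}
\dot a^\pm=\pm i\ell a^\pm+\sigma a^\mp,\qquad\sigma=\frac{k(\xi-kt)}{|K_t|^2}.
\end{align}

\begin{prop}\label{prop:lin}
Let $a^\pm$ be a nonzero solution of \eqref{ode}. If $\ell\ne0$, then $|a^+|^2+|a^-|^2$ has a finite, positive limit as $t\to\infty$. If $\ell=0$, then $a^h(t)=a^h(0)|K_t|/|K|$.
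\end{prop}

\begin{proof}
If $\ell=0$, then $\dot a^h=-\sigma a^h$, and $-\sigma=\frac d{dt}\log|K_t|$. Let now $\ell\neq0$ and $e=|a^+|^2+|a^-|^2$. Then
\begin{align*}
\dot e=4\sigma\Re(a^+\overline{a^-}),\qquad\tfrac d{dt}\Im(a^+\overline{a^-})=2\ell\,\Re(a^+\overline{a^-}).
\end{align*}
Hence $\tilde e=e-\frac{2\sigma}\ell\Im(a^+\overline{a^-})$ satisfies $|\frac d{dt}\tilde e|\le|\dot\sigma/\ell|\,e$. The claim follows, since $\tilde e/e\to1$ and $\dot\sigma$ is integrable.
\end{proof}

The coupling $\sigma$ is not integrable in time, and it is harmless only because of the oscillation. At the highest order we cannot divide by $\ell$ for all frequencies without losing derivatives. We will do so only where $\xi/k\gtrsim\jt$, since there $|\ell|\gtrsim|k|(1+\beta t)$. At the other frequencies $|\sigma|\lesssim\jt^{-1}$, and we accept polynomial growth.

\section{Bootstrap hypothesis and outline of proof}\label{sec:boot}

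Let $(\alpha,\beta)$ be $A$-admissible, let $(v,b)$ be a smooth mean-free solution of \eqref{pert}, and let $\phi$ be as in Theorem \ref{thm:main}. As long as $\beta+b_2>0$,
\begin{align*}
(x_1,x_2)=(x+\phi(t,x,y),\,y)
\end{align*}
are coordinates on $\T^2$. We denote by $u,h,p$ the functions $v/\beta$, $b/\beta$, $\pi/\beta$ in these coordinates. We normalize $p$ by $\int p\,dx_1dx_2=0$ and put $z^\pm=u\pm h$.

From now on $\nabla_t=(\p_1,\p_2-t\p_1)$ and $L=\alpha\p_1+\beta\p_2$, and integrals, norms and Fourier transforms refer to $(x_1,x_2)$. By the chain rule, the physical gradient is
\begin{align}\label{grad}
\ns=(\p_1^*,\p_2^*)=\nabla_t-h^\perp\p_1=\mathsf B\nabla_t,\qquad\mathsf B=\begin{pmatrix}1+h_2&0\\-h_1&1\end{pmatrix},
\end{align}
where $h^\perp=(-h_2,h_1)$. The physical area element is $J\,dx_1dx_2$ with $J=(1+h_2)^{-1}$. We write $\Delta_*=\ns\cdot\ns$.

\begin{lemma}\label{lem:eq}
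Let $D^\pm=\p_t\pm L+z_2^\pm L$. Then
\begin{align}\label{sys}
D^\mp z^\pm+z_2^\mp e_1+\ns p=0,\qquad\ns\cdot z^\pm=0.
\end{align}
Moreover, $J\ns\cdot F=\nabla_t\cdot(J\mathsf B^TF)$ for every vector field $F$, and
\begin{align}\label{J}
\p_tJ+L(Ju_2)=\p_tJ+L\big(J(\pm1+z_2^\pm)\big)=0.
\end{align}
\end{lemma}

\begin{proof}
The multivalued function $\Phi=\beta x_1-\alpha x_2$ has the physical gradient $(B_2,-B_1)$. Hence $B\cdot\nabla\Phi=0$, and by the induction equation the material derivative of $\Phi$ is constant in space. In the coordinates $(x,y)$ this derivative equals
\begin{align*}
\beta(\p_t\phi+v\cdot\nabla_t\phi)+\beta v_1-(\alpha+\beta t)v_2.
\end{align*}
This expression is mean-free, so it vanishes.

Thus the operator $\p_t+(V\pm B)\cdot\nabla$ annihilates $\Phi$ and maps $x_2$ to $\beta(\pm1+z_2^\pm)$. It therefore maps $x_1$ to $\alpha(\pm1+z_2^\pm)$, and so it equals $D^\pm$. The equations \eqref{MHD} now read $D^\mp(V\pm B)+\beta\ns p=0$. Since $D^\mp(V_s\pm B_s)=\beta z_2^\mp e_1$, we obtain \eqref{sys}.

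The formula for the divergence is the Piola identity. Finally, \eqref{J} states that the flows of $V$ and $V\pm B$ preserve area.
\end{proof}

We will also use the fields
\begin{align}\label{w}
w^\pm=J\mathsf B^Tz^\pm=(z_1^\pm-h_1w_2^\pm,\ Jz_2^\pm).
\end{align}
Since $w_2^h=1-J$, Lemma \ref{lem:eq} yields the linear equations
\begin{align}\label{wlin}
\nabla_t\cdot w^\pm=0,\qquad\p_tw_2^h=Lw_2^u.
\end{align}

Let $N\ge8$. Our \textbf{bootstrap hypothesis} is that on an interval $[0,T]$
\begin{align}\label{boot}
\|z(t)\|_5\le\eta\le\eta_0(A,N),
\end{align}
where $\eta_0$ is sufficiently small. We prove the following two estimates.

\begin{prop}[High frequency estimate]\label{prop:high}
There is a constant $C_0=C_0(A)$, independent of $N$, such that \eqref{boot} implies
\begin{align*}
\|z(t)\|_N\lesssim_N\jt^{C_0}\|z(0)\|_N\qquad\text{on }[0,T].
\end{align*}
\end{prop}

\begin{prop}[Low frequency estimate]\label{prop:low}
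Under \eqref{boot} there are functions $W^\pm$ such that, for $2\le n\le N-3$,
\begin{align*}
\jt\big(\|W^\pm-z_1^\pm\|_n+\|z_2^\pm\|_n\big)+\jt^2\|(\p_t\mp L)W^\pm\|_n\lesssim_N\|z\|_{n+3}.
\end{align*}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} (i) and (ii)]
Choose an integer $r\ge\max(4,6C_0)$ and put $N=s+r$, $\theta=3/r$ and $\delta=\eps/\beta\le c_0$. First let the data be smooth. At $t=0$ we have $\|\phi\|_{N+1}\lesssim_N\delta$, and hence $\|z(0)\|_N\lesssim_N\delta$.

Suppose that $\|z\|_s\le M\delta$ on $[0,T]$, where $M\ge1$ and $Mc_0\le\eta_0$. By Proposition \ref{prop:high} and interpolation,
\begin{align}\label{interp}
\|z\|_{s+3}\le\|z\|_s^{1-\theta}\|z\|_N^\theta\lesssim_NM^{1-\theta}\delta\jt^{1/2}.
\end{align}
The translations $e^{tL}$ are isometries of $H^s$ and $\jt^{-3/2}$ is integrable. Proposition \ref{prop:low} with $n=s$ therefore gives $\|W\|_s\lesssim_NM^{1-\theta}\delta$, and then $\|z\|_s\lesssim_NM^{1-\theta}\delta$. We fix $M=M(A,N)$ so large that this implies $\|z\|_s\le M\delta/2$, and that $\|z(0)\|_s\le M\delta/2$. Then we fix $c_0$. By continuity, $\|z\|_s\le M\delta$ holds, and the coordinates are defined, as long as the solution exists.

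Next we return to the coordinates $(x,y)=(x_1-\phi,x_2)$. As a function of $(x_1,x_2)$, the potential satisfies $\ns\phi=(h_2,-h_1)$, that is,
\begin{align*}
\p_1\phi=w_2^h,\qquad\p_2\phi=tw_2^h-w_1^h.
\end{align*}
By \eqref{vert} below, $\|\nabla\phi\|_{s-1}\lesssim_N\delta$. The change of coordinates is thus bounded on $H^s$, and $\|(v,b)\|_{H^s}\lesssim_N\eps$. In particular, the solution is global. The decay of $(v_2,b_2)$ follows from this bound by incompressibility and \eqref{freq}, exactly as for $w_2$ in Lemma \ref{lem:vert}. This proves (i).

By \eqref{interp} and Proposition \ref{prop:low}, the functions $\beta e^{\mp tL}W^\pm$ converge in $H^s$ to profiles $F^\pm$ with $\|F^\pm\|_s\lesssim_N\eps$. The same proposition with $n=s-3\ge2$ gives
\begin{align}\label{scat}
\|\beta z_1^\pm(t)-e^{\pm tL}F^\pm\|_{2}\lesssim_N\eps\jt^{-1},
\end{align}
and (ii) follows by Sobolev embedding.

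For data in $H^N$ we mollify and use local well-posedness. The estimates pass to the limit, and the profiles are obtained by compactness.
\end{proof}

In the rest of this section we assume \eqref{boot}.

\subsection{Vertical components and pressure}

\begin{lemma}\label{lem:vert}
The Fourier coefficients of $w_2^\pm$ vanish for $k=0$, and for $K\neq0$
\begin{align}\label{orr}
|\hat w_2^\pm|=\frac{|k|}{|K_t|}|\hat w^\pm|.
\end{align}
For $3\le n\le N$ and $f\in\{w_2^\pm,z_2^\pm\}$,
\begin{align}\label{vert}
\|f\|_{n-1}+\|\p_1f\|_{n-1}\lesssim_N\jt^{-1}\|z\|_n.
\end{align}
\end{lemma}

\begin{proof}
The first two claims follow from $\nabla_t\cdot w^\pm=0$ and $\int Jz_2^\pm=0$. Together with \eqref{freq} they give $\jt|k||\hat w_2|\le3|K||\hat w|$. Since $\|w\|_n\lesssim_N\|z\|_n$, this is \eqref{vert} for $w_2$. For $z_2^\pm=w_2^\pm/(1-w_2^h)$ we use the Moser estimates.
\end{proof}

Taking the divergence of the momentum equation shows that
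\begin{align}\label{Theta}
\Theta:=\ns p+2u_2e_1+\beta H,\qquad H:=z^-\cdot\ns z^+,
\end{align}
satisfies $\ns\cdot\Theta=0$. As $z^\pm$ are divergence-free, $\ns\cdot H$ is a sum of two Jacobians. With $\{f,g\}=\p_1f\p_2g-\p_2f\p_1g$, we find
\begin{align}\label{lap}
J\Delta_*p=-2\p_1u_2+\beta\{z_1^-,z_2^+\}+\beta\{z_1^+,z_2^-\}.
\end{align}

Let $\mathsf A=J\mathsf B^T\mathsf B$. This is a smooth function of $h$ that equals $I$ at $h=0$. Let $\mathsf P_t=\nabla_t\Delta_t^{-1}\nabla_t\cdot$ be the orthogonal projection onto gradients. If $J\Delta_*f=\nabla_t\cdot F+g$, then
\begin{align}\label{ellid}
\nabla_tf=\mathsf P_t\big(F-(\mathsf A-I)\nabla_tf\big)+\nabla_t\Delta_t^{-1}g.
\end{align}
Both multipliers are bounded uniformly in $t$. Absorbing the term with $\mathsf A-I$, first for $n=2$ and then for $2\le n\le N$, we obtain
\begin{align}\label{ell}
\|\nabla_tf\|_n\lesssim_N\|(F,g)\|_n+\|z\|_n\|(F,g)\|_2.
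\end{align}

\begin{lemma}\label{lem:p}
The pressure satisfies
\begin{align}
\|\nabla_tp\|_n&\lesssim_N\jt^{-1}\|z\|_{n+2},&&2\le n\le N-2,\label{p1}\\
\|\p_1p\|_n&\lesssim_N\jt^{-2}\|z\|_{n+3},&&2\le n\le N-3,\label{p2}\\
\|\nabla_tp\|_{n-1}+\|\Theta\|_{n-1}&\lesssim_N(\jt^{-1}+\beta\eta)\|z\|_n,&&3\le n\le N.\label{p3}
\end{align}
\end{lemma}

\begin{proof}
Each term on the right of \eqref{lap} contains a vertical component. Thus \eqref{p1} follows from \eqref{vert} and \eqref{ell}. By \eqref{freq} we have $\jt\|\p_1p\|_n\lesssim_N\|\nabla_tp\|_{n+1}$, which gives \eqref{p2}.

In $H$, the only term with an explicit factor $t$ is $tz_2^-\p_1z^+$. Hence $\|H\|_{n-1}\lesssim_N\eta\|z\|_n$ by \eqref{moser} and \eqref{vert}. We obtain \eqref{p3} from \eqref{ell} with $F=-J\mathsf B^T(2u_2e_1+\beta H)$ and $g=0$.
\end{proof}

Sobolev embedding and the second component of \eqref{sys} now give
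\begin{align}\label{Linf}
\|z\|_{W^{2,\infty}}+\jt\big(\|(z_2,w_2)\|_{W^{2,\infty}}+\|\ns p\|_{W^{1,\infty}}+\|\p_t(z_2,w_2)\|_\infty\big)\lesssim\eta.
\end{align}

\subsection{The pressure at highest order}
Let
\begin{align*}
E^2=\|\p_1^Nz\|^2+\|\p_2^Nz\|^2.
\end{align*}
Since $\int Jz^\pm=0$, Poincar\'e's inequality gives $\|z\|_N\lesssim_NE$. We fix $\p\in\{\p_1,\p_2\}$ and set
\begin{align*}
Z^\pm=\p^Nz^\pm,\qquad P=\p^Np.
\end{align*}
We call $f$ \emph{negligible}, and write $f\equiv0$, if $\|f\|\lesssim E/\jt$ with a constant independent of $N$. Any term bounded by $C_N\eta E/\jt$ is negligible, because $\eta_0$ is chosen after $N$. Every constant that depends on $N$ will come with such a factor $\eta$. This is why $C_0$ does not depend on $N$.

For $|\tau|\le1$ let $|f|_\tau=\|(1+|k|)^\tau f\|$. Multiplication by a function $a$ is bounded in these norms by $C\|a\|_{W^{1,\infty}}$, by interpolation and duality. We put
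\begin{align*}
Q=|Z_2|_{-1/2},\qquad P_0=-2\Delta_t^{-1}\p_1Z_2^u.
\end{align*}

\begin{lemma}\label{lem:P}
We can write $P=P_1+P_2$, where
\begin{align*}
|P_1|_{1/2}\lesssim Q,\qquad|P_1-P_0|_{1/2}\lesssim\eta Q,\qquad\|P_2\|\lesssim_N\eta(\jt^{-1}+\beta)E.
\end{align*}
Moreover, $\|P\|\lesssim E$ and $\p^N\ns p\equiv\ns P$.
\end{lemma}

\begin{proof}
Let $P_1$ be the mean-free solution of $J\Delta_*P_1=-2\p_1Z_2^u$. By \eqref{ellid}, for $\tau\in\{0,-\frac12\}$,
\begin{align*}
|\nabla_tP_1|_\tau\lesssim|Z_2|_\tau,\qquad|\nabla_t(P_1-P_0)|_\tau\lesssim\eta|Z_2|_\tau.
\end{align*}
As $1+|k|\le2|K_t|$, this gives the two bounds involving $Q$, and also $\|P_1\|\lesssim E$.

For $P_2=P-P_1$ we use the identity
\begin{align}\label{comm}
\p^N\ns f=\ns\p^Nf-[\p^N,h^\perp]\p_1f.
\end{align}
Let $R=[\p^N,h^\perp]\p_1p$. Applying $\p^N$ to $\ns\cdot\Theta=0$ gives
\begin{align*}
\Delta_*P_2=\ns\cdot R-\beta\ns\cdot\p^NH+[\p^N,h^\perp]\cdot\p_1\Theta.
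\end{align*}
Put $X=\eta(\jt^{-1}+\beta)E$. We treat the three terms in turn.
\begin{itemize}
\item By \eqref{moser} and \eqref{p3}, $\|R\|\lesssim_NX$.
\item We have $H=\sum_j\p_j^*(z_j^-z^+)$. By \eqref{comm} and \eqref{moser}, $\beta\p^NH=\sum_j\p_j^*f_j+f$ with $\|f_j\|+\|f\|\lesssim_N\beta\eta E$.
\item In the last commutator, the terms with at least two derivatives on $h$ are bounded by
\begin{align*}
\|\nabla^2h\|_\infty\|\Theta\|_{N-1}+\|h\|_N\|\p_1\Theta\|_\infty\lesssim_NX.
\end{align*}
The remaining term is $N\p_1(\p h^\perp\cdot\p^{N-1}\Theta)-N\p_1\p h^\perp\cdot\p^{N-1}\Theta$. Both products are bounded by $C_NX$ in $L^2$, and $\p_1f=\p_1^*(Jf)-f\p_1^*J$ for every $f$.
\end{itemize}
Altogether,
\begin{align*}
\Delta_*P_2=\sum_{i,j}\p_i^*\p_j^*f_{ij}+\sum_i\p_i^*f_i+f_0,
\end{align*}
where all the functions $f_{ij},f_i,f_0$ are bounded by $C_NX$ in $L^2$. In the coordinates $(x,y)$ the operator $\ns$ has the symbol $iK_t$, with $|K_t|\ge1$, and the $L^2$ norms in the two coordinate systems are comparable. Hence $P_2$ is within $C_NX$ of a constant. Being mean-free, it satisfies $\|P_2\|\lesssim_NX$. In particular, $\|P\|\lesssim E$.

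Both choices of $\p$ together give $\|p\|_N\lesssim_NE$. By \eqref{freq} and \eqref{p3},
\begin{align*}
\jt\|\p_1p\|_{N-1}\lesssim_N\|p\|_N+\|\nabla_tp\|_{N-1}\lesssim_NE.
\end{align*}
With \eqref{moser} and \eqref{Linf}, this improves the bound on $R$ to $\|R\|\lesssim_N\eta E/\jt$.
\end{proof}

\subsection{High frequency estimate: the good unknowns}
By \eqref{moser}, \eqref{vert} and \eqref{Linf},
\begin{align}\label{middle}
\|\p^jz_2\,\p^{N-j}\nabla z\|\lesssim_N\|\nabla z_2\|_\infty\|z\|_N+\|z_2\|_{N-1}\|\nabla^2z\|_\infty\lesssim_N\frac{\eta E}{\jt}
\end{align}
for $1\le j\le N-1$. Applying $\p^N$ to the first equation in \eqref{sys} and using Lemma \ref{lem:P}, we get
\begin{align}\label{Zeq}
D^\mp Z^\pm+Z_2^\mp(e_1+Lz^\pm)+\ns P\equiv0.
\end{align}
By \eqref{comm},
\begin{align*}
\ns\cdot Z^\pm=[\p^N,h_1]\p_1z_2^\pm-[\p^N,h_2]\p_1z_1^\pm.
\end{align*}
The first commutator is negligible by \eqref{moser} and \eqref{vert}. In the second, \eqref{middle} covers all terms but one. Thus
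\begin{align}\label{Zdiv}
\ns\cdot Z^\pm\equiv-Z_2^h\p_1z_1^\pm.
\end{align}
Finally, $w_2-z_2$ is at least quadratic in $z_2$, and $[\p^N,h_1]w_2$ is estimated by \eqref{moser} and \eqref{vert}. Hence \eqref{w} yields
\begin{align}\label{wZ}
\p^Nw_2^\pm\equiv Z_2^\pm,\qquad\p^Nw_1^\pm\equiv Z_1^\pm-h_1Z_2^\pm,
\end{align}
with errors bounded by $C_N\eta E/\jt$. In particular, $\|\p^Nw\|\lesssim E$.

Near critical times $Z_2$ is not negligible, so we have to remove it from \eqref{Zeq} and \eqref{Zdiv}. Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. Define
\begin{align*}
\rho(t,K)=\chi\Big(\frac{\xi}{k\jt}\Big)\quad\text{for }k\ne0,\qquad\rho=0\quad\text{for }k=0.
\end{align*}
Then $|\p_t\rho|\lesssim\jt^{-1}$. Since $\alpha$ and $\beta$ are positive,
\begin{align}\label{cone}
|\ell|\gtrsim|k|(1+\beta t)\quad\text{if }\tfrac\xi k\ge\tfrac14\jt,
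\end{align}
and an elementary computation gives
\begin{align}\label{offcone}
|K_t|\gtrsim|k|\jt\quad\text{if }\tfrac\xi k\notin\big[\tfrac12\jt,2\jt\big].
\end{align}
The good unknowns are
\begin{align}\label{U}
U^\pm=Z^\pm+\lambda(e_1+Lz^\pm),\qquad\lambda=\rho L^{-1}\p^Nw_2^h.
\end{align}
By \eqref{orr}, \eqref{wZ} and \eqref{cone},
\begin{align}\label{lam}
\|\lambda\|+\|L\lambda\|+\|\nabla_t\lambda\|\lesssim E,\qquad|\p_1\lambda|_\tau\lesssim\frac{|Z_2|_\tau+E/\jt}{1+\beta t}\quad(\tau\le0).
\end{align}
We also note that $\|U_2-Z_2\|\lesssim\eta E/\jt$ and $\|\lambda\|\lesssim\|Z_2\|+C_N\eta E$. Therefore
\begin{align}\label{equiv}
\|U\|\lesssim\|Z\|+C_N\eta E,\qquad\|Z\|\lesssim\|U\|+C_N\eta E.
\end{align}

\begin{lemma}\label{lem:U}
Let $\Xi=(1-w_2^u)U^++(1+w_2^u)U^-$. Then
\begin{align}
D^\mp U^\pm+\ns P&\equiv0,\label{Ueq}\\
\ns\cdot U^\pm&\equiv(1+Lz_1^\pm)\p_1\lambda-Z_2^h\p_1z_1^\pm,\label{Udiv}\\
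\ns\cdot\Xi&\equiv2(1+Lu_1)\p_1\lambda.\label{Xi}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{wlin},
\begin{align*}
D^\pm\lambda=\rho\,\p^Nw_2^\pm+(\p_t\rho)L^{-1}\p^Nw_2^h+z_2^\pm L\lambda.
\end{align*}
The last two terms are negligible by \eqref{cone}, \eqref{Linf} and \eqref{lam}. So is $(1-\rho)\p^Nw_2^\pm$, by \eqref{orr} and \eqref{offcone}. Hence $D^\pm\lambda\equiv Z_2^\pm$. Furthermore,
\begin{align*}
D^\mp Lz^\pm=-(Lz_2^\mp)(e_1+Lz^\pm)-L\ns p
\end{align*}
is bounded by $C\eta/\jt$ in $L^\infty$. Thus $D^\mp\big(\lambda(e_1+Lz^\pm)\big)\equiv Z_2^\mp(e_1+Lz^\pm)$, and \eqref{Ueq} follows from \eqref{Zeq}.

Since $\ns\cdot Lz^\pm=Lh^\perp\cdot\p_1z^\pm$, we have
\begin{align*}
\ns\cdot\big(\lambda(e_1+Lz^\pm)\big)=(1+Lz_1^\pm)\p_1^*\lambda+(Lz_2^\pm)\p_2^*\lambda+\lambda\,Lh^\perp\cdot\p_1z^\pm.
\end{align*}
The last two terms and $\p_1^*\lambda-\p_1\lambda=h_2\p_1\lambda$ are negligible by \eqref{Linf} and \eqref{lam}. Adding \eqref{Zdiv} gives \eqref{Udiv}.

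Finally, $\Xi=2U^u-2w_2^uU^h$. Here $w_2^u\ns\cdot U^h\equiv0$ by \eqref{Udiv}. From $\nabla_t\cdot w^u=0$ and \eqref{Linf} we obtain, in $L^\infty$,
\begin{align*}
\p_1^*w_2^u=O(\eta/\jt),\qquad\p_2^*w_2^u=-\p_1u_1+O(\eta/\jt).
\end{align*}
Therefore $\ns\cdot\Xi\equiv2\ns\cdot U^u+2U_2^h\p_1u_1$. Since $U_2^h\equiv Z_2^h$, the last term cancels the second term coming from \eqref{Udiv}. This is \eqref{Xi}.
\end{proof}

\subsection{High frequency estimate: the energy}\label{sec:energy}
Define the even, nonnegative multipliers
\begin{align*}
q=\frac{\rho\,k^2}{|\ell|\,|K_t|^2},\qquad1+m(t,K)=\exp\Big(4\int_t^\infty q(t',K)\,dt'\Big),
\end{align*}
where $q=0$ wherever $\rho=0$. Both vanish unless $k\neq0$ and $\xi/k\ge\frac14\jt$. For such frequencies $\int_t^\infty q\,dt'\le\pi/|\ell|$. By \eqref{cone},
\begin{align}\label{m}
(q+m)\big(|\ell|+(1+|k|)(1+\beta t)\big)\lesssim1.
\end{align}
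Our energy, and the quantity that it dissipates, are
\begin{align*}
\calE_\p&=\sum_\pm\Big(\int J(1\mp w_2^u)|U^\pm|^2+\langle mU^\pm,U^\pm\rangle\Big),\\
G^2&=\sum_\pm\langle(1+m)qU^\pm,U^\pm\rangle.
\end{align*}
By \eqref{equiv}, $\calE:=\calE_{\p_1}+\calE_{\p_2}\approx E^2$, with constants independent of $N$.

\begin{lemma}\label{lem:Q}
We have $(1+\beta t)^{-1/2}Q\lesssim G+E/\jt$.
\end{lemma}

\begin{proof}
By \eqref{wZ} we may replace $Z_2$ by $\p^Nw_2$. The frequencies in \eqref{offcone} contribute a negligible term, by \eqref{orr}. At all other frequencies with $k\neq0$ we have $\rho=1$ and $|\ell|\lesssim|k|(1+\beta t)$. Thus, again by \eqref{orr},
\begin{align*}
(1+\beta t)^{-1/2}Q\lesssim\|q^{1/2}\p^Nw\|+E/\jt.
\end{align*}
By \eqref{wZ} and \eqref{U},
\begin{align*}
\p^Nw^\pm\equiv U^\pm-\lambda e_1-\big(\lambda Lz^\pm+h_1Z_2^\pm e_1\big).
\end{align*}
The first term contributes at most $G$. The symbol $\rho/\ell$ is bounded and $\p^Nw_2^h\equiv U_2^h\equiv Z_2^h$. Hence
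\begin{align*}
\|q^{1/2}\lambda\|\lesssim G+E/\jt,\qquad|\lambda|_{-1/2}\lesssim Q+E/\jt.
\end{align*}
By \eqref{m} we have $\|q^{1/2}f\|\lesssim(1+\beta t)^{-1/2}|f|_{-1/2}$ for every $f$. The bracket therefore contributes at most $C\eta(1+\beta t)^{-1/2}(Q+E/\jt)$, and the part involving $Q$ can be absorbed.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
In this proof $\mathcal O$ denotes any quantity bounded by $CE^2/\jt$, with $C$ independent of $N$.

\textbf{The weighted part.} By \eqref{J} we have $\frac d{dt}\int Jf=\int JD^\pm f$ for every $f$. By \eqref{Linf}, $\|D^\pm w_2^u\|_\infty+\|J-1\|_\infty\lesssim\eta/\jt$. We use \eqref{Ueq}, integrate by parts, and apply \eqref{Xi} together with $\|P\|\lesssim E$:
\begin{align*}
\frac12\frac d{dt}\sum_\pm\int J(1\mp w_2^u)|U^\pm|^2&=-\int J\,\Xi\cdot\ns P+\mathcal O\\
&=2\langle P,(1+Lu_1)\p_1\lambda\rangle+\mathcal O.
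\end{align*}

\textbf{The multiplier part.} We have $\p_tm=-4q(1+m)$ and $\langle mU^\pm,LU^\pm\rangle=0$. Since $m\ell$ is bounded,
\begin{align*}
\langle mU^\pm,z_2^\mp LU^\pm\rangle=-\langle L(z_2^\mp mU^\pm),U^\pm\rangle=\mathcal O.
\end{align*}
Hence \eqref{Ueq} and \eqref{grad} give
\begin{align*}
\frac12\frac d{dt}\sum_\pm\langle mU^\pm,U^\pm\rangle&=-2G^2-2\langle mU^u,\ns P\rangle+\mathcal O\\
&=-2G^2+2\big\langle P,\,m\nabla_t\cdot U^u-\p_1(h^\perp\cdot mU^u)\big\rangle+\mathcal O.
\end{align*}
We insert $\nabla_t\cdot U^u=\ns\cdot U^u+h^\perp\cdot\p_1U^u$ and \eqref{Udiv}. The terms $m(h_2\p_1U_1^u)$ and $\p_1(h_2mU_1^u)$ are negligible, because $m$ and $mk$ are bounded. Adding the two parts, we arrive at
\begin{align}\label{id}
\tfrac12\tfrac d{dt}\calE_\p=-2G^2+2\big\langle P,(1+m)\p_1\lambda+\Upsilon\big\rangle+\mathcal O,
\end{align}
where
\begin{align*}
\Upsilon=(1+m)\big((Lu_1)\p_1\lambda\big)-m(Z_2^h\p_1u_1)+m(h_1\p_1U_2^u)-\p_1(h_1mU_2^u).
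\end{align*}
We write $m(h_1\p_1U_2^u)=m\p_1(h_1U_2^u)-m(U_2^u\p_1h_1)$. Then \eqref{Linf}, \eqref{lam} and \eqref{m} yield
\begin{align}\label{Ups}
|\Upsilon|_\tau\lesssim\eta\,\frac{|Z_2|_\tau+E/\jt}{1+\beta t},\qquad\tau\in\{0,-\tfrac12\}.
\end{align}

\textbf{The linear term.} By the definitions of $P_0$, $\lambda$ and $q$,
\begin{align*}
2|\langle P_0,(1+m)\p_1\lambda\rangle|\le4\big\|((1+m)q)^{1/2}Z_2^u\big\|\,\big\|((1+m)q)^{1/2}\p^Nw_2^h\big\|.
\end{align*}
Up to $\mathcal O$ we may replace the two functions on the right by $U_2^u$ and $U_2^h$. Since $4ab\le2(a^2+b^2)$, the parallelogram law bounds the result by $G^2+\mathcal O$.

\textbf{The nonlinear terms.} By Lemma \ref{lem:P}, \eqref{lam} and \eqref{Ups} with $\tau=-\frac12$,
\begin{align*}
|\langle P_1-P_0,(1+m)\p_1\lambda\rangle|+|\langle P_1,\Upsilon\rangle|\lesssim\frac{\eta Q^2}{1+\beta t}+\frac{E^2}{\jt}\lesssim\eta G^2+\frac{E^2}{\jt},
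\end{align*}
where the last step is Lemma \ref{lem:Q}. With $\tau=0$, and since $\beta/(1+\beta t)\lesssim\jt^{-1}$,
\begin{align*}
|\langle P_2,(1+m)\p_1\lambda+\Upsilon\rangle|\lesssim_N\eta\,\frac{\jt^{-1}+\beta}{1+\beta t}\,E^2\lesssim\frac{\eta E^2}{\jt}.
\end{align*}

For small $\eta_0$, the term $-2G^2$ in \eqref{id} absorbs all contributions involving $G$. Summing over $\p\in\{\p_1,\p_2\}$, we obtain
\begin{align*}
\tfrac d{dt}\calE\le2C_0\jt^{-1}\calE
\end{align*}
with $C_0=C_0(A)$. Gr\"onwall's inequality completes the proof.
\end{proof}

\subsection{Low frequency estimate}
Here we can afford to lose derivatives, so we invert $L$ at all frequencies with $k\ne0$. This is the only point in the proof of parts (i) and (ii) where \eqref{dioph} is used.

\begin{proof}[Proof of Proposition \ref{prop:low}]
The functions $w_2^\pm$ have no modes with $k=0$, so $g=L^{-1}w_2^h$ is well defined, with no such modes either. By \eqref{wlin}, \eqref{dioph} and \eqref{vert},
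\begin{align}\label{g}
(\p_t\pm L)g=w_2^\pm,\qquad\|g\|_n\lesssim_N\jt^{-1}\|z\|_{n+3}.
\end{align}
In particular, $\|g\|_\infty\lesssim\eta/\jt$. We define
\begin{align*}
W^\pm=z_1^\pm+g(1+Lz_1^\pm).
\end{align*}
The bounds for $W^\pm-z_1^\pm$ and $z_2^\pm$ follow from \eqref{g}, \eqref{moser} and \eqref{vert}.

The first component of \eqref{sys} reads
\begin{align*}
S^\pm:=(\p_t\mp L)z_1^\pm=-z_2^\mp(1+Lz_1^\pm)-\p_1^*p.
\end{align*}
By \eqref{vert} and \eqref{p1}, $\|S^\pm\|_j\lesssim_N\jt^{-1}\|z\|_{j+2}$ for $2\le j\le N-2$. Using \eqref{g} and $w_2^\mp-z_2^\mp=-h_2w_2^\mp$, we compute
\begin{align*}
(\p_t\mp L)W^\pm=-h_2w_2^\mp(1+Lz_1^\pm)+g\,LS^\pm-(1+h_2)\p_1p.
\end{align*}
Each of the first two terms contains two factors that decay like $\jt^{-1}$. The third term is controlled by \eqref{p2}. By \eqref{moser}, all three are bounded in $H^n$ by $C_N\jt^{-2}\|z\|_{n+3}$.
\end{proof}

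\section{Growth of vorticity and current, and the corollaries}\label{sec:growth}

\subsection{Growth of vorticity and current}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
In the coordinates $(x_1,x_2)$, the curl of $z^\pm$ is
\begin{align*}
\p_1^*z_2^\pm-\p_2^*z_1^\pm=t\p_1z_1^\pm+\big(\p_1^*z_2^\pm-\p_2z_1^\pm+h_1\p_1z_1^\pm\big).
\end{align*}
The bracket is bounded in $L^2$ by $C\eps/\beta$. By \eqref{scat},
\begin{align*}
t\,\|\beta\p_1z_1^\pm-e^{\pm tL}\p_1F^\pm\|\le C\eps.
\end{align*}
The physical area element is $J\,dx_1dx_2$ with $J=1+O(\jt^{-1})$, and (iii) follows.

For the last claim we fix $(\alpha,\beta)$ and consider the data $\vartheta(v,b)_0$, where $\vartheta\downarrow0$. Changing the sign of $(v,b)_0$ covers negative multiples. Norms and Fourier coefficients now refer to $(x,y)$, and constants may depend on $\beta$ and on $(v,b)_0$.

By assumption, $(v,b)_0$ has a nonzero Fourier coefficient at some $K$ with $k\ne0$, and $\ell\neq0$ by \eqref{dioph}. Let $(v,b)^{lin}$ be the solution of the linearized equations with data $(v,b)_0$. By Proposition \ref{prop:lin}, there is $c>0$ such that
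\begin{align*}
\sum_\pm|(\hat v_1^{lin}\pm\hat b_1^{lin})(T,K)|\ge c\qquad\text{for all large }T.
\end{align*}
By (i), the nonlinearity in \eqref{pert} is bounded in $L^2$ by $C_T\vartheta^2$ on $[0,T]$. Duhamel's formula gives
\begin{align*}
\|(v,b)(T)-\vartheta(v,b)^{lin}(T)\|\le C_T\vartheta^2.
\end{align*}
Omitting $\phi$ in (ii) costs at most $\|\phi\|_\infty\|\nabla F^\pm\|_\infty\le C\vartheta^2$. Hence
\begin{align*}
\sum_\pm|\hat F^\pm(K)|\ge c\vartheta-C\vartheta/T-C_T\vartheta^2.
\end{align*}
This is positive if we first choose $T$ large and then $\vartheta$ small.
\end{proof}

\subsection{Generic fields and the cone}

\begin{proof}[Proof of Corollary \ref{cor:ae}]
For almost every $(\alpha,\beta)$ we have $\beta\ne0$ and, for some $\gamma>0$,
\begin{align*}
|\alpha k+\beta\xi|\ge\gamma|K|^{-2}\qquad\text{for all }K\ne0.
\end{align*}
By the symmetry $B\mapsto-B$ we may assume that $\beta>0$. Choose an integer $n\ge0$ with $\alpha'=\alpha+n\beta>0$. Since $\alpha'k+\beta\xi=\alpha k+\beta(\xi+nk)$, the pair $(\alpha',\beta)$ is $A$-admissible for some $A$.

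By the local theory, sufficiently small data yield a solution on $[0,n]$ of size $O(\eps)$ in $H^{s+r}$. The functions $(v,b)(t+n,x-ny,y)$ are periodic and solve \eqref{pert} with the field $(\alpha',\beta)$. Theorem \ref{thm:main} applies to them. Since $(x,y)\mapsto(x-ny,y)$ is a fixed automorphism of $\T^2$, the estimate (i) carries over to $(v,b)$.
\end{proof}

The same substitution also transfers scattering and the growth of vorticity and current to these fields.

\begin{proof}[Proof of Corollary \ref{cor:cone}]
Let $A=\max(\alpha,2/\alpha)$, and let $\mathcal B$ be the set of all $\beta\in(0,1)$ for which \eqref{dioph} holds. In view of Theorem \ref{thm:main}, it remains to estimate the measure of its complement. We may assume that $\beta_0\le\alpha/2$.

Suppose that \eqref{dioph} fails at $(k,\xi)$ for some $\beta<\beta_0$, where without loss of generality $k\ge1$. Then $|\alpha k+\beta\xi|<\alpha/2$, and so $|\xi|>\alpha k/(2\beta_0)$. For fixed $(k,\xi)$, these values of $\beta$ lie in an interval of length at most $2|\xi|^{-3}$. Therefore
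\begin{align*}
|(0,\beta_0)\setminus\mathcal B|\le\sum_{k\ge1}\ \sum_{|\xi|>\alpha k/(2\beta_0)}\frac2{|\xi|^3}\le C\beta_0^2.&\qedhere
\end{align*}
\end{proof}

The vertical flux enters the argument in two ways. It makes the Alfv\'en frequency grow along the critical frequencies, and it makes the field lines graphs over the vertical axis. Whether the size $c_0\beta$ can be enlarged, so that the cone of Corollary \ref{cor:cone} opens up to typical perturbations of the stationary solution, is a question that our proof leaves open.

\end{document}
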